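\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\RR{{\mathbb R}}
\def\GGS{{\mathcal G}^{s}}
\def\sing{{\rm sing}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title[Analyticity and Gevrey class regularity for vortex sheets]
{On the analyticity and Gevrey class regularity of vortex sheet solutions to the Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove partial regularity for weak solutions of the two-dimensional Euler equations whose
vorticity is a measure bounded from below. Delort's solutions retain the analytic or Gevrey-class
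regularity of the datum outside a closed set, whose area grows at a rate bounded by the mass of the
singular part of the vorticity. For every weak solution with nonnegative vorticity issuing from a
vortex sheet of circulation $\Gamma$, the support of the vorticity has area at most $C\Gamma t$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $D$ be the plane, or a bounded planar domain with smooth boundary and outer normal $n$. An ideal
fluid in $D$, with velocity $u$ and pressure $p$, obeys
\begin{align}
&\partial_t u+\ddiv(u\otimes u)+\nabla p=0 \quad\mbox{in } D\times(0,T),\tag{E.1}\label{E1}\\
&\ddiv u=0\quad\mbox{in } D\times(0,T),\tag{E.2}\label{E2}\\
&u\cdot n=0\quad\mbox{on }\partial D\times(0,T).\tag{E.3}\label{E3}
\end{align}
We take initial velocities of locally finite energy whose vorticity
\begin{align}
\omega_0=\curl u(0)\tag{E.4}\label{E4}
\end{align}
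is a finite measure bounded from below. The model case is a nonnegative vortex sheet placed in an
analytic flow of arbitrary sign. Delort \cite{De} proved that such data give rise to global weak
solutions. His compactness argument does not show that any of the initial regularity survives. In
particular, it leaves open how much of the fluid is invaded by the sheet once the
Kelvin--Helmholtz instability has destroyed it.

Here we bound the area of the set on which analytic or Gevrey-class regularity is lost. The bound
holds for all time, and is linear in time and in the circulation. No regularity of the sheet and no
bound on the velocity are assumed.

The earlier work falls into five groups.
\begin{enumerate}
\item For classical solutions, analyticity persists by the results of Bardos, Benachour, and Zerner
\cite{BBZ,BB}. It propagates locally along particle paths, as shown by Alinhac and M\'etivier
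\cite{AM} and Le Bail \cite{Lb}. Gevrey classes were treated by Levermore and Oliver \cite{LO} on
the torus and by Kukavica and Vicol \cite{KV} in bounded domains. These theorems require a Lipschitz
velocity. The lower bounds on the radius in \cite{KV} are expressed through
$\int_0^t\|u\|_{W^{1,\infty}}$, which is infinite for a vortex sheet.

\item An analytic sheet remains analytic for a short time \cite{SSBF}. It may then develop
singularities \cite{Mo,DR,CO}. By the work of Lebeau \cite{Le} and Wu \cite{Wu}, a nondegenerate
sheet which has lost analyticity cannot be continued as a moderately regular curve. For later times
one has the weak solutions of \cite{De,Ma,Sc}.

\item The closest results concern the confinement of nonnegative vorticity; see Marchioro and
Pulvirenti \cite{MP}, Marchioro \cite{Mar}, and Iftimie, Sideris, and Gamblin \cite{ISG}. For point
vortices in a bounded background see \cite{LM}. These works control the \emph{distance} which the
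vorticity may travel. A measure of mass $\Gamma$ induces a speed of at most $\Gamma/(2\pi d)$ at
distance $d$, and near a sheet this leads to a layer of width of order $(\Gamma t)^{1/2}$. Such a
bound says nothing about the fluid inside the layer.

\item In experiments, mixing layers thicken linearly \cite{BR}. The same rate appears in the convex
integration solutions of Sz\'ekelyhidi \cite{Sz} and of Mengual and Sz\'ekelyhidi \cite{MS}.
Kalinin, Menon, and Wu \cite{KMW} proved a linear upper bound for a mixing length defined through
horizontal averages. An averaged bound does not locate a region in which the flow is regular.

\item Flows of Sobolev vector fields are well defined almost everywhere \cite{DL}, and they are
Lipschitz off sets of small measure \cite{CD}. Bouchut and Crippa \cite{BC} extended this theory to
fields with integrable vorticity. It does not reach general measures, and it produces measurable
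sets rather than open ones.
\end{enumerate}

For $1\le s\le\infty$, let $\Sigma^s(t)$ be the set of points of $D$ near which $\omega(t)$ is not a
function of Gevrey-class $s$. Here $s=1$ means real-analytic and $s=\infty$ means smooth. This set
is closed in $D$, and by elliptic regularity the velocity is of Gevrey-class $s$ in its complement.
We write $|E|$ for the area of $E$, and $\|\omega^\sing(t)\|$ for the mass of the part of
$\omega(t)$ which is singular with respect to area. The solution classes are defined in
Section~\ref{sec:notation}. The Delort solutions are the limits of smooth Euler flows with mollified
data and, in the plane, also the vanishing viscosity limits. Our main result is as follows.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following properties. Let $u$ be a weak solution of
\eqref{E1}--\eqref{E4} on $[0,T]$ with vorticity bounded below.
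\begin{enumerate}
\item[(a)] If $u$ is a Delort solution, then for all $1\le s\le\infty$ and $0\le t\le T$,
\begin{align}\label{eq:main:a}
|\Sigma^s(t)|\le|\Sigma^s(0)|+C\int_0^t\|\omega^\sing(t')\|\,dt'.
\end{align}
\item[(b)] If $u$ is any weak solution with $\omega\ge0$, then for all $t_1,t_2\in[0,T]$,
\begin{align}\label{eq:main:b}
|\supp\omega(t_2)|\le|\supp\omega(t_1)|+C\left|\int_{t_1}^{t_2}\|\omega^\sing(t)\|\,dt\right|.
\end{align}
\end{enumerate}
\end{theorem}

For nonnegative vorticity in the plane we also estimate the radius of analyticity. Let $S_\delta(t)$
be the set of points at distance less than $\delta$ from $\supp\omega(t)$. At a point outside
$S_\delta(t)$, the function $u_1-iu_2$ is holomorphic, with radius of convergence at least $\delta$.

\begin{theorem}\label{thm:radius}
Let $D=\RR^2$, and let $u$ be a weak solution with $\omega\ge0$ and total mass at most $\Gamma$.
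There are absolute constants $C$ and $\delta_0$ such that, for $0<\delta\le\delta_0$ and
$0\le t\le T$,
\begin{align}\label{eq:radius}
|S_{\tau(t)}(t)|\le|S_\delta(0)|+C\Gamma t,
\qquad\mbox{where}\quad \tau(t)=\delta^{20\exp(C\Gamma t)}.
\end{align}
\end{theorem}

\begin{remark}
We record three consequences.

First, suppose that $\omega\ge0$ has mass at most $\Gamma$, and that $\omega_0$ is supported on a
closed null set, such as a rectifiable curve. Then $u(t)$ is irrotational and analytic outside a
closed set of area at most $C\Gamma t$. For a sheet with velocity jump $U$ this is a mean thickness
of at most $CUt$, which is the rate in (4) above.

Second, such a sheet cannot dissolve at once into an integrable vorticity. Indeed, if
$\omega(t)\in L^1$ for almost every $t$ in some interval $(0,t_0)$, then \eqref{eq:main:b} forces
$\omega(t)=0$ there, and hence $\omega_0=0$.

Third, when the vorticity is integrable there is no loss at all. A Delort solution with integrable
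vorticity which is initially analytic off a closed null set is analytic off a closed null set at
every time. No uniqueness theorem is needed for this; for non-uniqueness with unbounded vorticity
see \cite{Ch,HQSZ}.
\end{remark}

\begin{remark}
The results are two-dimensional and interior, and they use the lower bound on $\omega$ in an
essential way. A dipole of tiny circulation can travel at any speed (cf.\ the construction in
\cite{BCK}), so we do not expect them to hold for signed measures. We do not know a solution for
which $|\Sigma^s(t)|$ actually grows linearly. We also leave untouched two larger questions about
the radius of analyticity of classical solutions without boundary. One is whether it can vanish in
finite time in three dimensions; blowup is known for smooth data \cite{OA,ABC}. The other is whether
it can decay double exponentially for finite energy flows in two dimensions (cf.\ \cite{KS,CZ}).
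\end{remark}

The proof rests on a differential inequality, valid at every scale, for a singularly weighted mass
of the vorticity (Lemma~\ref{lem:mass}). It comes from the symmetrization of Delort and Schochet
\cite{De,Sc}, and it is related to the moment estimates of \cite{MP,ISG}. An induction on scales
then shows that a particle keeps an entire disc free of the sheet, provided that the strain it
accumulates down to scale $r$ is a small multiple of $\log(1/r)$. This logarithmic allowance, and
the splitting of a density into a bounded part and a part of small mass, are taken from
\cite{CD,BC}. For a measure the allowance is exceeded on a set of area $O(\Gamma t)$, uniformly in
$r$. Inside the free discs we use shrinking Lagrangian neighborhoods, as in \cite{AM,KV}.

\subsection*{Organization of the paper}
Section~\ref{sec:notation} fixes the solution classes and localizes the equation.
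Section~\ref{sec:short} proves a short time result along one trajectory
(Theorem~\ref{thm:short}). It relies on Lemmas~\ref{lem:mass} and~\ref{lem:gevrey}, whose proofs
occupy Sections~\ref{sec:mass} and~\ref{sec:gevrey}. In Section~\ref{sec:global} we count the
trajectories to which this result applies, and deduce Theorems~\ref{thm:main}
and~\ref{thm:radius}. Two auxiliary lemmas are collected in the appendix.

\section{Notation and preliminary remarks}\label{sec:notation}

We write $x^\perp=(-x_2,x_1)$ and $K(x)=x^\perp/(2\pi|x|^2)$. The open disc of center $y$ and radius
$r$ is $B(y,r)$, and $\|\mu\|$ is the total variation of a measure $\mu$. Unless stated otherwise,
$C,C_0,C_1,\ldots$ are absolute constants.

\subsection*{Weak solutions}
\begin{definition}
A field $u\in L^\infty(0,T;L^2_{\rm loc}(D))$ is a \emph{weak solution with vorticity bounded below}
if it satisfies \eqref{E1}--\eqref{E2} in the sense of distributions and the following hold.
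\begin{enumerate}
\item The vorticity $\omega(t)=\curl u(t)$ is a measure whose total variation is bounded in $t$, and
$\omega\ge-M$ for some constant $M$.
\item If $D=\RR^2$, then $u=K*\omega$. If $D$ is bounded, then $u\in L^\infty(0,T;L^2(D))$ and
\eqref{E3} holds.
\end{enumerate}
\end{definition}

Testing \eqref{E1} with $\nabla^\perp\phi$ gives
\begin{align}\label{eq:weak}
\frac{d}{dt}\int\phi\,d\omega=-\int u\otimes u:\nabla\nabla^\perp\phi\,dx,
\qquad\phi\in C_c^\infty(D).
\end{align}
Thus $\omega$ has a representative which is weak-$*$ continuous on $[0,T]$. We always use this
representative, and likewise for bounded solutions of transport equations.

\begin{definition}
Such a solution is a \emph{Delort solution} if it is the limit in $L^1_{\rm loc}([0,T]\times D)$ of
smooth Euler solutions $u^n$ with initial vorticities $\varphi_n*(\chi_n\omega_0)$. Here
$\varphi_n\ge0$ are mollifiers and $0\le\chi_n\le1$ are cutoffs which exhaust $D$. When $D=\RR^2$,
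the $u^n$ may instead solve the Navier--Stokes equations, with viscosities tending to zero.
\end{definition}

These are the solutions furnished by \cite{De,Ma}; for the strong convergence see \cite{DM}. We use
only the following comparison property. For each $\beta_0\in L^\infty(D)$ with
$\beta_0\le\omega_0$, there is a bounded function $\beta$ with $\beta(0)=\beta_0$ and
\begin{align}\label{eq:beta}
\partial_t\beta+\ddiv(u\beta)=0,\qquad\nu:=\omega-\beta\ge0.
\end{align}
To see this, let $\beta^n$ solve the same linear equation as $\curl u^n$, with the datum
$\varphi_n*(\chi_n\beta_0)$. By the maximum principle, $|\beta^n|\le\|\beta_0\|_{L^\infty}$ and
$\beta^n\le\curl u^n$. Any weak-$*$ limit of $\beta^n$ has the required properties. For an arbitrary
weak solution with $\omega\ge0$, \eqref{eq:beta} holds with $\beta=0$.

Until the last step of the proof, we fix a weak solution and a bounded $\beta$ satisfying
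\eqref{eq:beta}. Note that $\nu^\sing=\omega^\sing$.

\subsection*{Gevrey classes and the regular set}
Let $1\le s<\infty$. A function $f$ is of class $\GGS$ near a point if, in a neighborhood of the
point, $|\partial^\alpha f|\le Q^{|\alpha|+1}|\alpha|!^s$ for some $Q$ and all $\alpha$. We set
${\mathcal G}^\infty=C^\infty$. For fixed $s$ we define the open set
\begin{align*}
G(t)=\{y\in D:\ \nu(t)=0\mbox{ and }\beta(t)\in\GGS\mbox{ near }y\}\subset D\setminus\Sigma^s(t).
\end{align*}

\subsection*{Localization}
Let $V$ be an open set with compact closure in $D$. Choose $\zeta,\chi',\chi\in C_c^\infty(D)$ with
values in $[0,1]$, such that $\zeta=1$ on $V$, $\chi'=1$ near $\supp\zeta$, and $\chi=1$ near
$\supp\chi'$. Let $u=\nabla^\perp\psi$, with $\psi$ of zero mean on a fixed disc, and put
\begin{align*}
\mu=\chi\nu\ge0,\qquad\Psi=\psi-\frac1{2\pi}\log|\cdot|*\mu,\qquad b=\nabla^\perp(\chi'\Psi).
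\end{align*}
The function $\Psi$ is bounded in $L^1_{\rm loc}$ uniformly in time, and $\Delta\Psi=\beta$ near
$\supp\chi'$. By interior estimates, $b$ is a compactly supported divergence-free field with bounded
curl. Moreover,
\begin{align}\label{eq:split}
u=b+K*\mu\quad\mbox{and}\quad\omega=\beta+\mu\qquad\mbox{near }\supp\zeta.
\end{align}
Hence $b$ is bounded, and there is a constant $A\ge1$, independent of time, such that
\begin{align}\label{eq:A}
\|\mu(t)\|\le A,\qquad|b(t,x)-b(t,y)|\le A|x-y|\log\big(e+|x-y|^{-1}\big).
\end{align}
Set
\begin{align*}
H_\phi(x,x')=\tfrac12K(x-x')\cdot\big(\nabla\phi(x)-\nabla\phi(x')\big),
\qquad\mbox{so that}\quad|H_\phi|\le C\|\nabla^2\phi\|_{L^\infty}.
\end{align*}
By Lemma~\ref{lem:sym}, after increasing $A$ we have
\begin{align}\label{eq:mu}
\left|\frac{d}{dt}\int\phi\,d\mu-\int b\cdot\nabla\phi\,d\mu-\iint H_\phi\,d\mu\,d\mu\right|
\le A\|\phi\|_{C^2(\RR^2\setminus V)}
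\end{align}
for all smooth $\phi$ which tend to zero at infinity together with their first two derivatives.

\begin{remark}\label{rem:plane}
If $D=\RR^2$, $\omega\ge0$, and $\|\omega(t)\|\le1$, then no cutoffs are needed. In that case
\eqref{eq:split}--\eqref{eq:mu} hold with $\beta=0$, $\mu=\omega$, $b=0$, $V=\RR^2$, and $A=1$,
the right side of \eqref{eq:mu} being zero.
\end{remark}

\subsection*{Weighted masses}
For $\rho>0$ let $K_\rho(z)=z^\perp/(2\pi(\rho^2+|z|^2))$ be Krasny's kernel \cite{Kr}, and define
\begin{align*}
v_\rho=b+K_\rho*\mu,\qquad
L_\rho(t,y)=\int\frac{d\mu(t,x)}{\rho^2+|x-y|^2},\qquad
I_\rho(t,y)=\int\frac{d\mu(t,x)}{(\rho^2+|x-y|^2)^2}.
\end{align*}
The field $v_\rho$ is bounded, log-Lipschitz, and divergence-free. It therefore has a unique flow,
which consists of area-preserving homeomorphisms of $\RR^2$. Direct comparison of the kernels gives
\begin{align}
&|\nabla K_\rho*\mu|\le CL_\rho,\qquad
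L_\rho(t,y)\le3L_\rho(t,y')\quad\mbox{if }|y-y'|\le\rho,\label{eq:same}\\
&L_{\rho/2}\le L_\rho+3\rho^2I_\rho,\qquad|v_{\rho/2}-v_\rho|\le\rho^2(I_\rho+A).\label{eq:next}
\end{align}
For the last bound, write $\langle z\rangle=(\rho^2+|z|^2)^{1/2}$ and note that
$|K_{\rho/2}-K_\rho|\le\rho^2\langle z\rangle^{-3}\le\rho^2(\langle z\rangle^{-4}+1)$.

Finally, for $\kappa>0$ we set $V_\kappa=\{y:B(y,\kappa)\subset V\}$.

\section{Short time local estimates}\label{sec:short}

Fix $0<\kappa\le1$. The argument uses two lemmas. The first one controls the weighted mass along the
regularized flow.

\begin{lemma}\label{lem:mass}
Let $0<\rho\le1/10$, and let $y(t)$ be a trajectory of $v_\rho$ contained in $V_\kappa$. Then, for
almost every $t$,
\begin{align}\label{eq:mass}
\frac{d}{dt}I_\rho(t,y(t))\le
C_0\Big(L_\rho(t,y(t))+A\log\frac1\rho\Big)I_\rho(t,y(t))+C_0A\kappa^{-6}.
\end{align}
\end{lemma}

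The second one is a local persistence statement, in which nothing is assumed outside a neighborhood
of one trajectory.

\begin{lemma}\label{lem:gevrey}
Let ${\mathcal O}$ be a relatively open subset of $[t_1,t_2]\times\RR^2$. Assume that $u$ and $\beta$
are bounded in ${\mathcal O}$ and satisfy
\begin{align*}
\ddiv u=0,\qquad\curl u=\beta,\qquad\partial_t\beta+\ddiv(u\beta)=0\qquad\mbox{in }{\mathcal O}.
\end{align*}
Let $X$ be a trajectory of $u$ on $[t_1,t_2]$ whose graph lies in ${\mathcal O}$, and let
$1\le s\le\infty$. If $\beta(t_1)\in\GGS$ near $X(t_1)$, then $\beta(t_2)\in\GGS$ near $X(t_2)$.
\end{lemma}

Let $\delta>0$ and $r=\delta^{16}$, and let $Y$ be a trajectory of $v_r$ on $[t_1,t_2]$. We assume
that
\begin{align}
&A(t_2-t_1)\le\epsilon,\qquad\int_{t_1}^{t_2}L_r(t,Y(t))\,dt\le\epsilon\log\frac1r,\label{eq:h1}\\
&Y(t)\in V_{2\kappa}\ \mbox{ for }t_1\le t\le t_2,\qquad
\mu(t_1)=0\ \mbox{ on }B(Y(t_1),\delta).\label{eq:h2}
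\end{align}
The absolute constant $\epsilon$ is fixed in \eqref{eq:eps} below. Throughout this section $\delta$
is small, depending only on $A$ and $\kappa$. Put
\begin{align*}
\lambda(t)=L_r(t,Y(t))+A\log\frac1r\ge1.
\end{align*}
By \eqref{eq:A} and \eqref{eq:same}, there is an absolute constant $C_1\ge2$ such that
\begin{align}\label{eq:vr}
|v_r(t,y)-\dot Y(t)|\le(C_1-1)\lambda(t)R
\qquad\mbox{whenever }|y-Y(t)|\le R\mbox{ and }r^{5/4}\le R\le r.
\end{align}
With $C_0\geq 1$ the constant of Lemma~\ref{lem:mass}, we choose
\begin{align}\label{eq:eps}
\epsilon=\min\Big\{\frac1{40C_0},\frac1{32C_1}\Big\},\qquad
R(t)=r\exp\Big(-4C_1\int_{t_1}^t\lambda\Big).
\end{align}
By \eqref{eq:h1} we have $\int_{t_1}^{t_2}\lambda\le2\epsilon\log(1/r)$, and so
$r^{5/4}\le R(t)\le r$. Consider the tube
\begin{align*}
{\mathcal O}=\{(t,y):\ t_1\le t\le t_2,\ |y-Y(t)|<R(t)\}.
\end{align*}
Its time slices lie in $V_\kappa$. Suppose that a field $v$ satisfies
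\begin{align}\label{eq:out}
|v(t,y)-\dot Y(t)|\le C_1\lambda(t)R(t)\qquad\mbox{in }{\mathcal O}.
\end{align}
Let $1/2\le\theta<1$. Since $\dot R=-4C_1\lambda R$, the quantity $|y(t)-Y(t)|-\theta R(t)$ is
increasing along any trajectory $y(t)$ of $v$ in ${\mathcal O}$. Consequently, under \eqref{eq:out},
a trajectory through a point of ${\mathcal O}$ remains in a compact subset of ${\mathcal O}$ when it
is followed backward to time $t_1$.

Let $\rho_j=2^{-j}r$. We claim that
\begin{align}\label{eq:claim}
I_{\rho_j}\le\rho_j^{-1/2}\qquad\mbox{in }{\mathcal O},\quad\mbox{for all }j\ge0.
\end{align}
Fix $j\ge0$, write $\rho=\rho_j$, and assume \eqref{eq:claim} for all smaller indices. Summing
\eqref{eq:next} over these indices and using \eqref{eq:same}, we find that in ${\mathcal O}$
\begin{align}
L_\rho(t,y)&\le L_r(t,y)+Cr^{3/2}\le3L_r(t,Y(t))+1,\label{eq:Lrho}\\
|v_\rho(t,y)-v_r(t,y)|&\le CAr^{3/2}\le r^{5/4}\le\lambda(t)R(t).\label{eq:vrho}
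\end{align}
By \eqref{eq:vr} and \eqref{eq:vrho}, the field $v_\rho$ satisfies \eqref{eq:out}. Hence each point
of ${\mathcal O}$ is joined, inside ${\mathcal O}$, by a trajectory of $v_\rho$ to a point $(t_1,y)$
with $|y-Y(t_1)|<r\le\delta/2$. At that point \eqref{eq:h2} gives
\begin{align*}
I_\rho(t_1,y)\le A(\delta/2)^{-4}=16Ar^{-1/4}.
\end{align*}
Along the trajectory, \eqref{eq:Lrho} and \eqref{eq:h1} give
\begin{align*}
C_0\int\Big(L_\rho+A\log\frac1\rho\Big)dt\le5C_0\epsilon\log\frac1\rho\le\frac18\log\frac1\rho.
\end{align*}
Lemma~\ref{lem:mass} and Gr\"onwall's inequality now yield
\begin{align*}
I_\rho\le\big(16Ar^{-1/4}+C_0\kappa^{-6}\big)\rho^{-1/8}\le r^{-3/8}\rho^{-1/8}\le\rho^{-1/2}
\qquad\mbox{in }{\mathcal O}.
\end{align*}
This proves \eqref{eq:claim}, and shows that \eqref{eq:out} holds for every $v_{\rho_j}$.

It follows from \eqref{eq:claim} that
\begin{align*}
\mu\big(t,B(y,\rho_j)\big)\le4\rho_j^4I_{\rho_j}(t,y)\le4\rho_j^{7/2}
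\qquad\mbox{for all }(t,y)\in{\mathcal O}.
\end{align*}
The disc $B(Y(t),R(t))$ is covered by at most $C\rho_j^{-2}$ discs of radius $\rho_j$ centered in it.
Letting $j\to\infty$, we conclude that $\mu(t)$ vanishes on $B(Y(t),R(t))$, for every
$t\in[t_1,t_2]$.

In particular $v_{\rho_j}\to b+K*\mu=u$ in ${\mathcal O}$. So $u$ is bounded in ${\mathcal O}$ and
satisfies \eqref{eq:out}, and $\curl u=\beta$ there by \eqref{eq:split}. Thus $u$ is locally
log-Lipschitz in ${\mathcal O}$. Its trajectory $X$ with $X(t_2)=Y(t_2)$ stays in ${\mathcal O}$ back
to time $t_1$, and $X(t_1)\in B(Y(t_1),r)$. Applying Lemma~\ref{lem:gevrey} to $X$, and noting that
$r^{5/4}=\delta^{20}$, we arrive at the following statement.

\begin{theorem}\label{thm:short}
There are an absolute constant $\epsilon>0$ and a number $\delta_0=\delta_0(A,\kappa)>0$ with the
following property. Let $0<\delta\le\delta_0$ and $r=\delta^{16}$, and let $Y$ be a trajectory of
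$v_r$ which satisfies \eqref{eq:h1}--\eqref{eq:h2}. Then
\begin{align*}
\mu(t_2)=0\quad\mbox{on }B(Y(t_2),\delta^{20}).
\end{align*}
If in addition $B(Y(t_1),\delta)\subset G(t_1)$, then $Y(t_2)\in G(t_2)$.
\end{theorem}

\section{The weighted mass estimate}\label{sec:mass}

\begin{proof}[Proof of Lemma~\ref{lem:mass}]
Let $\langle x\rangle=(\rho^2+|x|^2)^{1/2}$ and $\phi(x)=\langle x\rangle^{-4}$, so that
$\nabla\phi=-4x\langle x\rangle^{-6}$. We apply \eqref{eq:mu} to the test function
$\phi(\cdot-y(t))$. The time dependence is admissible, since $y$ is Lipschitz and
$y\mapsto\phi(\cdot-y)$ is smooth with values in $C^2$. As $y(t)\in V_\kappa$, the right side of
\eqref{eq:mu} is at most $CA\kappa^{-6}$.

At a given time, translate so that $y(t)=0$. Then $\dot y=b(0)-\int K_\rho(x')\,d\mu(x')$, and
\begin{align}\label{eq:dI}
\frac{d}{dt}I_\rho\le\int\nabla\phi(x)\cdot\big(b(x)-b(0)\big)\,d\mu(x)
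+\iint{\mathcal K}(x,x')\,d\mu(x)\,d\mu(x')+CA\kappa^{-6},
\end{align}
where, after symmetrizing the contribution of $\dot y$,
\begin{align*}
{\mathcal K}(x,x')=H_\phi(x,x')
+\tfrac12\big(\nabla\phi(x)\cdot K_\rho(x')+\nabla\phi(x')\cdot K_\rho(x)\big).
\end{align*}
By \eqref{eq:A} we have $|b(x)-b(0)|\le A\langle x\rangle\log(e+1/\rho)$. Hence the first term on the
right of \eqref{eq:dI} is at most $CA\log(1/\rho)I_\rho$.

For the second term, put $z=x\cdot x'^\perp$, $p=\langle x\rangle$, and $q=\langle x'\rangle$. Since
$(x-x')^\perp\cdot x=(x-x')^\perp\cdot x'=-z$, we have
\begin{align}\label{eq:kernel}
{\mathcal K}(x,x')=\frac z\pi
\left(\frac{p^{-6}-q^{-6}}{|x-x'|^2}-\frac1{p^6q^2}+\frac1{p^2q^6}\right).
\end{align}
This expression is symmetric in $x$ and $x'$, so we may assume that $p\le q$. We show that
\begin{align}\label{eq:kernel:bound}
|{\mathcal K}(x,x')|\le Cp^{-4}q^{-2}.
\end{align}
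We use the elementary bounds $|z|\le pq$, $|z|\le p|x-x'|$, and $q-p\le|x-x'|$.

Suppose first that $q\le4p$. Then $|p^{-6}-q^{-6}|\le6p^{-7}|x-x'|$. So each of the three terms in
\eqref{eq:kernel}, including the factor $z$, is at most $Cp^{-6}$. This gives
\eqref{eq:kernel:bound}.

Suppose next that $q>4p$. Then $|x-x'|\ge3q/4$, and
\begin{align*}
\big||x-x'|^2-q^2\big|=\big||x|^2-2x\cdot x'-\rho^2\big|\le3pq.
\end{align*}
The two largest terms in \eqref{eq:kernel} therefore cancel to leading order, namely
\begin{align*}
\frac{|z|}{p^6}\left|\frac1{|x-x'|^2}-\frac1{q^2}\right|
\le C\,\frac{pq}{p^6}\,\frac{pq}{q^4}=\frac C{p^4q^2}.
\end{align*}
The remaining terms are at most $Cpq\,(q^{-8}+p^{-2}q^{-6})\le Cp^{-4}q^{-2}$. This completes the
proof of \eqref{eq:kernel:bound}.

Since $\mu\ge0$, \eqref{eq:kernel:bound} implies that
$\iint|{\mathcal K}|\,d\mu\,d\mu\le CI_\rho L_\rho$. Inserting this in \eqref{eq:dI} gives
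\eqref{eq:mass}.
\end{proof}

\section{The Gevrey-class estimate}\label{sec:gevrey}

In this section we prove Lemma~\ref{lem:gevrey}. We first establish smoothness, and then estimate
the derivatives over time steps of a fixed length.

\subsection*{Smoothness near the trajectory}
By interior elliptic estimates, $u$ is locally log-Lipschitz and locally in $W^{1,2}$, uniformly in
time. Thus its trajectories are unique, and the flow and its inverse are locally H\"older
continuous. Moreover, $\beta$ is constant along trajectories, by the uniqueness of bounded solutions
of the transport equation with a divergence-free Sobolev field \cite{DL}.

Let ${\mathcal O}'\subset{\mathcal O}$ be the union of the trajectories issuing from a small disc
about $X(t_1)$ on which $\beta(t_1)$ is smooth. In the relatively open set ${\mathcal O}'$ we have
$\beta\in L^\infty_tC^{0,\gamma}_{\rm loc}$ for some $\gamma\in(0,1)$. If
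$\beta\in L^\infty_tC^{k,\gamma}_{\rm loc}$, then $u\in L^\infty_tC^{k+1,\gamma}_{\rm loc}$ by the
Schauder estimates. The flow and its inverse then have the same regularity as $u$, and so does
$\beta$. By induction, there is $R_*>0$ such that each spatial derivative of $u$ and $\beta$ is
bounded on the set $\{|y-X(t)|\le R_*\}$. This settles the case $s=\infty$. Let $\ell$ be a bound
for the operator norm of $\nabla u$ on this set.

\subsection*{Weighted norms}
Let $s<\infty$. With an absolute constant $C_2\ge1$ to be given by \eqref{eq:elliptic}, set
\begin{align*}
h=8C_2,\qquad P=4C_2+\ell,\qquad\Lambda=64hP,\qquad m_k=\frac{h^kk!^s}{(k+1)^2}.
\end{align*}
Suppose that $\beta(t_0)\in\GGS$ near $X(t_0)$. We show that $\beta(t)\in\GGS$ near $X(t)$ for all
$t\le t_2$ with $0\le t-t_0<1/\Lambda$. Since $\Lambda$ depends only on $\ell$, finitely many such
steps prove the lemma.

Pass to the coordinates $(y-X(t))/R$, with velocity $(u-\dot X)/R$, where $R\le R_*$ is small. This
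leaves the equations and the bound $\ell$ unchanged. For $R$ small enough we have, in the new
coordinates,
\begin{align*}
|\partial^\alpha\beta(t_0)|\le m_{|\alpha|}\quad\mbox{for }|\alpha|\ge1,
\qquad|u|\le\ell\qquad\mbox{on }B(0,1).
\end{align*}
Let $d(t,y)=1-|y|-\Lambda(t-t_0)$, and define
\begin{align*}
W_k=\sup d^k\max_{|\alpha|=k}|\partial^\alpha\beta|,\qquad
U_k=\sup d^k\max_{|\alpha|=k,\ i=1,2}|\partial^\alpha u_i|.
\end{align*}
The (essential) suprema are taken over $\{t_0\le t\le t_2,\ d>0\}$. These numbers are finite, and
$U_0,U_1\le\ell$.

\subsection*{The elliptic and transport bounds}
Recall the interior estimate (cf.~\cite[Section 3.4]{GT})
\begin{align*}
|\nabla f(y)|\le C\sigma^{-1}\sup_{B(y,\sigma)}|f|+C\sigma\sup_{B(y,\sigma)}|\Delta f|.
\end{align*}
We apply it to the derivatives of $u$ of order $k-1$, with $\sigma=d/(2k)$. Since
$\Delta u=\nabla^\perp\beta$ and $(1-1/(2k))^k\ge1/2$, we obtain
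\begin{align}\label{eq:elliptic}
U_k\le C_2(kU_{k-1}+W_k),\qquad k\ge1.
\end{align}
Next, the Leibniz rule gives, for $|\alpha|=k\ge1$,
\begin{align*}
|(\partial_t+u\cdot\nabla)\partial^\alpha\beta|\le2d^{-k-1}\sum_{j=1}^k\binom kjU_jW_{k+1-j}.
\end{align*}
Along trajectories, $d$ decreases at a rate of at least $\Lambda-\ell\ge\Lambda/2$. Backward
trajectories thus remain in $\{d>0\}$, and along them
$\int_{t_0}^td^{-k-1}\le2(\Lambda k)^{-1}d(t)^{-k}$. As $d\le1$, it follows that
\begin{align}\label{eq:transport}
W_k\le m_k+\frac4{\Lambda k}\sum_{j=1}^k\binom kjU_jW_{k+1-j}.
\end{align}

\subsection*{The induction}
We need the two inequalities
\begin{align}\label{eq:comb}
km_{k-1}\le\frac4hm_k,\qquad\sum_{j=1}^k\binom kjm_jm_{k+1-j}\le8hk\,m_k.
\end{align}
The first is immediate. For the second, $\binom kj\ge k+1-j$ when $1\le j\le k$, and hence
\begin{align*}
\binom kjj!^s(k+1-j)!^s=k!^s\binom kj^{1-s}(k+1-j)^s\le k\,k!^s.
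\end{align*}
It remains to note that $\sum_{j=1}^k(j+1)^{-2}(k+2-j)^{-2}\le8(k+1)^{-2}$.

We now prove that $W_k\le2m_k$ and $U_k\le Pm_k$ for all $k\ge1$. We have $U_0\le Pm_0$. Assume the
bounds for indices less than $k$, and let $\xi=\max\{2,W_k/m_k\}$. By \eqref{eq:elliptic} and
\eqref{eq:comb},
\begin{align*}
U_k\le\Big(\frac P2+C_2\xi\Big)m_k\le\frac{P\xi}2m_k.
\end{align*}
Therefore $U_jW_{k+1-j}\le P\xi\,m_jm_{k+1-j}$ for all $1\le j\le k$; when $k=1$ we use instead that
$U_1\le\ell\le Pm_1$. From \eqref{eq:transport} and \eqref{eq:comb} we get
\begin{align*}
\frac{W_k}{m_k}\le1+\frac{32hP}\Lambda\,\xi=1+\frac\xi2.
\end{align*}
This forces $\xi=2$, and both bounds hold for $k$. They show that $\beta(t)\in\GGS$ near $y=0$ for
$t-t_0<1/\Lambda$, which completes the proof of Lemma~\ref{lem:gevrey}.\qed

\section{Global persistence}\label{sec:global}

We first estimate the area of the set of particles which violate \eqref{eq:h1}. We then iterate in
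time and remove the localization.

\subsection*{The exceptional particles}
Fix a level $N\ge0$. Let $f(t)$ be the density of the absolutely continuous part of $\mu(t)$, and
write
\begin{align*}
\mu=\min\{f,N\}\,dx+\mu_N,\qquad\|\mu_N\|=\|\mu^\sing\|+\int(f-N)_+\,dx.
\end{align*}
For $r\le1/10$ we have
\begin{align*}
\int_{|z|\le1}\frac{dz}{r^2+|z|^2}=\pi\log(1+r^{-2})\le10\log\frac1r.
\end{align*}
Hence
\begin{align*}
L_r\le(A+10N)\log\frac1r+L_r',\qquad\mbox{where}\quad
L_r'(t,y)=\int_{|x-y|\le1}\frac{d\mu_N(t,x)}{r^2+|x-y|^2},
\end{align*}
and $\|L_r'(t)\|_{L^1(\RR^2)}\le10\log(1/r)\|\mu_N(t)\|$. Assume that
\begin{align}\label{eq:step}
(A+10N)(t_2-t_1)\le\epsilon/2.
\end{align}
Let $Y(t,a)$ be the flow of $v_r$ with $Y(t_1,a)=a$, and let $E_r$ be the set of $a\in\RR^2$ for which
\eqref{eq:h1} fails. For $a\in E_r$ we have
$\int_{t_1}^{t_2}L_r'(t,Y(t,a))\,dt\ge(\epsilon/2)\log(1/r)$. Since the flow preserves area,
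Chebyshev's inequality gives
\begin{align}\label{eq:bad}
|E_r|\le C_*\int_{t_1}^{t_2}\|\mu_N(t)\|\,dt,\qquad C_*=\frac{20}\epsilon.
\end{align}
The logarithms have cancelled, and $C_*$ does not depend on $r$, $A$, or $N$. The constants $A$ and
$N$ affect only the length of the time step.

\subsection*{A local inequality for the regular set}
Let $\eta\in C_c^\infty(D)$ with $0\le\eta\le1$. Choose $V$ and $\kappa$ so that
$\supp\eta\subset V_{2\kappa}$. Assume \eqref{eq:step}, let $\delta\le\delta_0$ and $r=\delta^{16}$,
and set $G_\delta=\{a:B(a,\delta)\subset G(t_1)\}$. We claim that for $a\in G_\delta\setminus E_r$,
\begin{align}\label{eq:label}
\eta(a)\le\big(\eta{\bf1}_{G(t_2)}\big)(Y(t_2,a))+\int_{t_1}^{t_2}|v_r\cdot\nabla\eta|(t,Y(t,a))\,dt.
\end{align}
Indeed, if the trajectory leaves $\supp\eta$ at some time, then the integral alone dominates
$\eta(a)$. Otherwise Theorem~\ref{thm:short} gives $Y(t_2,a)\in G(t_2)$, and \eqref{eq:label} follows
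from the fundamental theorem of calculus.

We integrate \eqref{eq:label} in $a$, use \eqref{eq:bad}, and let $\delta\to0$. The sets $G_\delta$
increase to $G(t_1)$, and $v_r\to u$ in $L^1(\supp\eta)$ uniformly in time. Thus
\begin{align*}
\int_{G(t_1)}\eta\le\int_{G(t_2)}\eta+\int_{t_1}^{t_2}\!\!\int_D|u\cdot\nabla\eta|
+C_*\int_{t_1}^{t_2}\|\mu_N(t)\|\,dt.
\end{align*}
This inequality is additive in the time interval. Subdividing, we find that it holds for all
$t_1<t_2$, without the restriction \eqref{eq:step}. We may now let $N\to\infty$. By dominated
convergence and $\|\mu^\sing\|\le\|\omega^\sing\|$,
\begin{align}\label{eq:local}
\int_{G(t_1)}\eta\le\int_{G(t_2)}\eta+\int_{t_1}^{t_2}\!\!\int_D|u\cdot\nabla\eta|
+C_*\int_{t_1}^{t_2}\|\omega^\sing(t)\|\,dt.
\end{align}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(a) Let $\Omega$ be an open set with compact closure in $D\setminus\Sigma^s(0)$. Put
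$\beta_0=\omega_0$ on $\Omega$ and $\beta_0=-M$ elsewhere. Then $\beta_0$ is bounded and
$\beta_0\le\omega_0$, so there is a function $\beta$ as in \eqref{eq:beta}. For this $\beta$ we have
$\Omega\subset G(0)$ and $G(t)\subset D\setminus\Sigma^s(t)$. We apply \eqref{eq:local} on $[0,t]$, let
$\Omega$ exhaust $D\setminus\Sigma^s(0)$, and pass to complements. The result is
\begin{align*}
\int_{\Sigma^s(t)}\eta\le|\Sigma^s(0)|+\int_0^t\!\!\int_D|u\cdot\nabla\eta|
+C_*\int_0^t\|\omega^\sing(t')\|\,dt'.
\end{align*}
Taking for $\eta$ the cutoffs of Lemma~\ref{lem:cutoff} and using Fatou's lemma, we obtain
\eqref{eq:main:a}.

(b) Take $\beta=0$, so that $G(t)=D\setminus\supp\omega(t)$. For $t_1<t_2$, \eqref{eq:main:b} follows
from \eqref{eq:local} and Lemma~\ref{lem:cutoff} in the same way. For $t_1>t_2$, let $J$ be a
reflection of the plane. The field $-Ju(T-t,Jx)$ is a weak solution in $JD$, with the nonnegative
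vorticity $\omega(T-t,Jx)$. We apply the previous case to it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:radius}]
Rescaling time and amplitude, we may assume that $\Gamma=1$. We use Remark~\ref{rem:plane}, with
$\kappa=1$ and $N=0$, so that $\delta_0$ is an absolute constant. Let $t_2-t_1\le\epsilon/2$. By
Theorem~\ref{thm:short}, the map $Y(t_2,\cdot)$ sends the complement of $S_\delta(t_1)\cup E_r$ into the
complement of $S_{\delta^{20}}(t_2)$. It is an area-preserving bijection, so \eqref{eq:bad} gives
\begin{align*}
|S_{\delta^{20}}(t_2)|\le|S_\delta(t_1)|+C_*(t_2-t_1).
\end{align*}
The interval $[0,t]$ is covered by $k\le1+2t/\epsilon$ such steps. They replace $\delta$ by
$\delta^{20^k}$, and $20^k\le20e^{Ct}$. This proves \eqref{eq:radius}.
\end{proof}

\appendix
\section{}

\begin{lemma}\label{lem:sym}
The measure $\mu$ of Section~\ref{sec:notation} satisfies \eqref{eq:mu} if $A$ is large enough. In
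the setting of Remark~\ref{rem:plane}, it satisfies \eqref{eq:mu} with zero right side.
\end{lemma}

\begin{proof}
This is the symmetrization of \cite{De,Sc}. Suppose first that $\supp\phi\subset\supp\zeta$. Denote
spatial mollification by a subscript $\sigma$. Integrating by parts and using \eqref{eq:split} and the
oddness of $K$, we have for small $\sigma$
\begin{align*}
-\int u_\sigma\otimes u_\sigma:\nabla\nabla^\perp\phi
=\int\omega_\sigma u_\sigma\cdot\nabla\phi
=\int\beta_\sigma u_\sigma\cdot\nabla\phi+\int\mu_\sigma b_\sigma\cdot\nabla\phi
+\iint H_\phi\,d\mu_\sigma\,d\mu_\sigma.
\end{align*}
For almost every $t$, the nonnegative measure $\mu(t)$ belongs to $H^{-1}_{\rm loc}$ and so has no
atoms. The kernel $H_\phi$ is bounded, and is continuous off the diagonal, which is a null set for
$\mu\otimes\mu$. Moreover $u_\sigma\to u$ in $L^2_{\rm loc}$ and $b_\sigma\to b$ uniformly. We may
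therefore let $\sigma\to0$. Subtracting the equation \eqref{eq:beta} for $\beta$ from \eqref{eq:weak}
gives
\begin{align}\label{eq:exact}
\frac{d}{dt}\int\phi\,d\mu=\int b\cdot\nabla\phi\,d\mu+\iint H_\phi\,d\mu\,d\mu.
\end{align}

For general $\phi$, write $\phi=\zeta\phi+\phi'$. Then \eqref{eq:exact} holds for $\zeta\phi$. For
$\phi'$, each of the three terms in \eqref{eq:exact} is bounded by a constant times
$\|\phi'\|_{C^2}$. For the left side, this is seen by testing \eqref{eq:weak} and \eqref{eq:beta} with
$\chi\phi'$. Since $1-\zeta$ vanishes on $V$, the norm $\|\phi'\|_{C^2}$ is at most a constant times
$\|\phi\|_{C^2(\RR^2\setminus V)}$. These constants depend only on the cutoffs and on the solution,
which proves \eqref{eq:mu}.

In the setting of Remark~\ref{rem:plane}, the same computation gives \eqref{eq:exact} for all
$\phi\in C_c^\infty(\RR^2)$. It extends to the decaying test functions by density in $C^2$.
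\end{proof}

\begin{lemma}\label{lem:cutoff}
There are functions $\eta_n\in C_c^\infty(D)$ with $0\le\eta_n\le1$, such that $\eta_n\to1$ pointwise
in $D$ and $\int_0^T\int_D|u\cdot\nabla\eta_n|\to0$.
\end{lemma}

\begin{proof}
If $D=\RR^2$, let $\eta_n(x)=\eta(|x|/n)$, where $\eta=1$ on $[0,1]$ and $\eta=0$ on $[2,\infty)$. The
functions
\begin{align*}
k_n(y)=\int|K(x-y)\cdot\nabla\eta_n(x)|\,dx
\end{align*}
are uniformly bounded. They tend to zero for each $y$, because $|x\cdot K(x-y)|\le C|y|/|x|$ when
$|x|\ge2|y|$. Since $\int|u\cdot\nabla\eta_n|\le\int k_n\,d|\omega|$, dominated convergence concludes
the proof in this case.

If $D$ is bounded, we allow constants to depend on $D$. Let $g$ be the Dirichlet Green function, and
let $\varrho$ be the distance to $\partial D$. Then
\begin{align*}
u=\int\nabla_x^\perp g(\cdot,y)\,d\omega(y)+u^0.
\end{align*}
Here $u^0(t)$ is a bounded curve in the finite-dimensional space of smooth fields which are
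divergence-free, curl-free, and tangent to $\partial D$. Let $\eta_n=1-\eta(n\varrho)$, with $\eta$ as
above. For any field $w$ which is continuous near $\partial D$ and tangent to it, we have
$\int|w\cdot\nabla\eta_n|\to0$. This applies to $u^0$, and to $\nabla_x^\perp g(\cdot,y)$ for each
$y\in D$.

By dominated convergence, it remains to bound $n\int_{\{\varrho<2/n\}}|\nabla_xg(x,y)|\,dx$ uniformly
in $n$ and $y$. We use the classical estimate
\begin{align*}
|\nabla_xg(x,y)|\le C\min\big\{|x-y|^{-1},\ \varrho(y)|x-y|^{-2}\big\},
\end{align*}
together with $|\{\varrho<2/n\}\cap B(y,\sigma)|\le C\sigma/n$. Summing over dyadic annuli, the region
$|x-y|\ge\varrho(y)/2$ contributes at most $C$. The region $|x-y|<\varrho(y)/2$ meets
$\{\varrho<2/n\}$ only if $\varrho(y)\le4/n$, and it then contributes at most $Cn\varrho(y)\le C$.
\end{proof}

\end{document}
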